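\documentclass[a4paper,11pt]{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage{tikz}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Hex}{\mathsf H}
\newcommand{\E}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}

\begin{document}

\title[The spectral honeycomb conjecture for short periods]{The spectral
honeycomb conjecture for lattice tilings and for partitions with a short period}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the regular hexagon is the unique minimizer of the first Dirichlet
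eigenvalue among planar sets of given area which tile by lattice translations.
No convexity or regularity is assumed. More generally, we prove the hexagonal
conjecture, for the largest eigenvalue of the cells, for all periodic partitions
with at most two cells per period, and for all partitions having one period
shorter than the wavelength. We also show that, for every even $k$, regular
hexagons form the unique minimal $k$-partition of a suitable flat torus with
half-integer circulation. The proof uses a single problem with one-sided boundary conditions,
related to an Aharonov--Bohm problem with poles sliding along nodal lines,
and combines it with rearrangements in varying lattice directions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper deals with the optimality of regular hexagons in spectral partition
problems. For an open set $D\subset\R^2$ we denote by $\lambda_1(D)$ the bottom of
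the spectrum of the Dirichlet Laplacian. Let $\Hex$ be the open regular hexagon of
unit area, and let
\[
\Lambda=\lambda_1(\Hex)\approx 18.59 .
\]
Given a bounded domain $\Omega$, let $\mathfrak L_k(\Omega)$ be the infimum of
$\max_i\lambda_1(D_i)$ over all families of $k$ disjoint nonempty open subsets of
$\Omega$. The \emph{hexagonal}, or \emph{spectral honeycomb}, conjecture states that
\begin{equation}\label{eq:conj}
\lim_{k\to\infty}\frac{|\Omega|\,\mathfrak L_k(\Omega)}{k}=\Lambda ,
\end{equation}
see \cite{BHV,HHT}. Caffarelli and Lin \cite{CL} formulated it for the mean of the
eigenvalues in place of their maximum. It is the spectral counterpart of the
honeycomb theorem of Hales \cite{Hales}.

We work with the periodic form of the problem. If $\Gamma\subset\R^2$ is a lattice,
let $|\Gamma|$ be the area of a fundamental cell and $\ell(\Gamma)$ the length of a
shortest nonzero vector. By a \emph{$\Gamma$-periodic $k$-partition} we mean a family
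of nonempty open sets $D_1,\dots,D_k\subset\R^2$ such that the sets
\[
D_i+\gamma,\qquad 1\le i\le k,\quad\gamma\in\Gamma,
\]
are pairwise disjoint. The cells need not be bounded, connected or regular, and they
need not fill the plane. A partition of a square can be repeated periodically, and a
periodic partition can be used to fill a large square. Hence, for the square,
\eqref{eq:conj} is equivalent to the validity of
\begin{equation}\label{eq:per}
\max_{1\le i\le k}\lambda_1(D_i)\ge\frac{k\Lambda}{|\Gamma|}
\end{equation}
for all $\Gamma$, all $k$ and all $\Gamma$-periodic $k$-partitions.

The Faber--Krahn inequality gives \eqref{eq:per} with $\pi j_0^2\approx18.17$ in place
of $\Lambda$, where $j_0$ is the first zero of the Bessel function $J_0$. Bourgain
\cite{Bourgain} and Steinerberger \cite{Steinerberger} improved this constant by a very
small amount. The conjecture is supported by the computations in \cite{BHV,BBO}, and
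hexagonal tilings of flat tori are constructed in \cite{BL} as candidate minimizers.
For convex cells, the problem is reduced in \cite{BFVV} to Faber--Krahn inequalities
for polygons. The honeycomb asymptotics is known for the Cheeger constant \cite{BF}.
Among recent results, we mention the study of convergence rates for planar spectral
partitions in \cite{Cen}, and the determination of the minimal $3$-partition of the disk
in \cite{Sundqvist}.

To our knowledge, \eqref{eq:per} was open for cells with free curved boundaries even
when $k=1$. In that case it asks whether $\Hex$ is the best lattice tile. The closest
work we know is \cite{CFN}, which studies the analogous question for nonlocal
perimeters and discusses the hexagon as a candidate. Our main result settles the case
$k=1$ and gives \eqref{eq:per}, for every $k$, as soon as one period is short.

\begin{Theorem}\label{t:main}
Every $\Gamma$-periodic $k$-partition satisfies
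\begin{equation}\label{eq:main}
\max_{1\le i\le k}\lambda_1(D_i)\ge
\min\bigg\{\frac{k\Lambda}{|\Gamma|},\ \frac{4\pi^2}{\ell(\Gamma)^2}\bigg\}.
\end{equation}
Assume that $k\Lambda\,\ell(\Gamma)^2<4\pi^2|\Gamma|$, which is the case if
$k\,\ell(\Gamma)^2\le2|\Gamma|$. Then \eqref{eq:per} holds, and equality implies that
the sets $D_i+\gamma$ coincide, up to null sets, with the cells of a tiling by regular
hexagons.
\end{Theorem}

Equality occurs for every $k$: it is enough to take a sublattice of index $k$ of the
lattice of the honeycomb which contains one of its shortest vectors. For one or two
cells per period, no condition on the lattice is needed.

\begin{Corollary}\label{c:two}
If $k\in\{1,2\}$, then \eqref{eq:per} holds for every lattice $\Gamma$, with equality
only for the regular honeycomb. In particular, if the translates of an open set $D$ by
a lattice tile the plane up to a null set, then
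\[
|D|\,\lambda_1(D)\ge\Lambda,
\]
with equality only if $D$ is a regular hexagon up to a null set.
\end{Corollary}

Periodicity in a second direction is not essential either.

\begin{Corollary}\label{c:one}
Let $D_1,\dots,D_k$ be open subsets of $\R\times(0,T)$ whose translates by the integer
multiples of $(\ell,0)$ are pairwise disjoint. If
$\lambda_1(D_i)\le\lambda<4\pi^2/\ell^2$ for all $i$, then
$k\le\lambda\ell T/\Lambda$.
\end{Corollary}

Thus the honeycomb has the largest density among all arrangements of bounded cells with
$\lambda_1\le\lambda$ that have a period shorter than the wavelength
$2\pi/\sqrt\lambda$. The honeycomb itself belongs to this class.

The same proof gives a family of minimal partition problems which are solved by regular
hexagons, with no restriction at all on the competitors. Let $h=\sqrt3\,a$ and $2ah=1$.
For $k$ even, the torus
\[
\T_k=(\R/2a\Z)\times(\R/kh\Z)
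\]
is tiled by $k$ translates of $\Hex$. The constant vector potential $A=(\pi/2a,0)$ has no
magnetic field and has circulation $\frac12$ along the horizontal circles. For an open set
$D\subset\T_k$, let $\lambda_1^A(D)$ be the first Dirichlet eigenvalue of $(i\nabla+A)^2$
in $D$.

\begin{Theorem}\label{t:AB}
Let $k$ be even and let $D_1,\dots,D_k$ be disjoint nonempty open subsets of $\T_k$. Then
$\max_i\lambda_1^A(D_i)\ge\Lambda$. The tiling by regular hexagons gives equality. Up to
translations and null sets, it is the only partition which does so.
\end{Theorem}

Without the circulation, the minimal $k$-partition of $\T_k$ consists of strips, see
\cite[Section 1.3]{BL}.

All these statements follow from a sharp Poincar\'e inequality on a flat cylinder
$C=(\R/2a\Z)\times(0,h)$, where now $a,h>0$ are arbitrary. Let $\cZ$ be the class of
functions $w\in H^1(C)$ such that $\int_Cw=0$ and, for almost every $y$, the continuous
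function $w(\cdot,y)$ has a zero.

\begin{Theorem}\label{t:poincare}
For every $w\in\cZ$,
\begin{equation}\label{eq:poincare}
\int_C|\nabla w|^2\ge\min\bigg\{\frac{\Lambda}{2ah},\ \frac{\pi^2}{a^2}\bigg\}\int_Cw^2 .
\end{equation}
\end{Theorem}

\begin{remark}
We do not prove the full conjecture \eqref{eq:conj}. The function $\cos(\pi x/a)$ shows
that the second term in \eqref{eq:poincare} cannot be removed, so the method does not
reach partitions with three or more cells per period and no short period. We also do not
treat the mean of the eigenvalues, except for $k=1$, where it equals the maximum.
\end{remark}

One step of the proof (Section \ref{sec:profile}) draws on the analysis of Aharonov--Bohm operators with a moving
pole by Abatangelo and Felli \cite{AF}. Triple points of a spectral partition are poles of
half-integer circulation \cite{NT,HH}. In \cite{AF} a pole is moved along a nodal line.
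After a change of gauge the pole becomes the tip of a Dirichlet crack, and eigenvalues for
different tips are compared through the minimax principle. The outcome is that a simple
eigenvalue crosses its value monotonically, and is stationary exactly when the
eigenfunction vanishes at the tip to order at least $\frac32$. Mixed Dirichlet--Neumann
problems of this kind were used in \cite{BHV} to compute candidate partitions.

Section \ref{sec:profile} gives a global analogue of this picture. The honeycomb eigenfunction vanishes to order
$\frac32$ at the tips, and for this reason it satisfies two one-sided boundary conditions
at once (Remark \ref{rem:tip}). It therefore solves an eigenvalue problem of Signorini
type, in which the position of the poles is not prescribed. A single inequality then
compares it with all other positions of the poles. This differs from the monotonicity formula
and the blow-up analysis of \cite{AF}, which give information near one position only. It
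also differs from the criterion of \cite{BCCM}, which compares partitions in a fixed
homology class.

Two more ingredients are needed. A rearrangement straightens the unknown cracks, and so
reduces every competitor to the Signorini problem. Repeating it in another lattice
direction drives the lattice to the hexagonal one. This iteration is modelled on the proof
of P\'olya and Szeg\H{o} \cite{PS} that the equilateral triangle is optimal among
triangles.

\bigskip

Section \ref{sec:prel} collects the facts on rearrangements and introduces the Signorini
problem. In Section \ref{sec:poinc} we reduce periodic partitions to the class $\cZ$, and
the class $\cZ$ to the Signorini problem. Section \ref{sec:profile} solves that problem for
the hexagonal lattice, and Section \ref{sec:mono} compares the other lattices with the
hexagonal one. Theorem \ref{t:poincare} and its equality case are proved in Section
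\ref{sec:sharp}, and the results on partitions in Section \ref{sec:final}.

\medskip
\noindent{\bf Notation.}
\begin{itemize}
\item[-] Functions are real valued unless otherwise stated, and $w^\pm=\max\{\pm w,0\}$.
\item[-] For $a,h>0$ we write $t=h/a$, $R=(0,a)\times(0,h)$ and
$C=(\R/2a\Z)\times(0,h)$.
\item[-] For a nonzero function $w$ on $R$, $C$ or $\R^2$, we set
$\E(w)=2ah\int|\nabla w|^2\big/\int w^2$.
\item[-] For $W$ defined on $R$, $\widetilde W$ is its extension to $C$ which is even in $x$.
\item[-] $\Gamma_{a,h}=\Z(2a,0)+\Z(a,h)$. This lattice has $|\Gamma_{a,h}|=2ah$, and it is
hexagonal for $t=\sqrt3$.
\end{itemize}

\section{Preliminaries}\label{sec:prel}

\subsection{Neumann eigenfunctions of the rectangle}
Let $\sigma(x,y)=(a-x,h-y)$. A function $w$ on $R$ is called \emph{even} if
$w\circ\sigma=w$, and \emph{odd} if $w\circ\sigma=-w$. Even and odd functions are orthogonal
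both in $L^2(R)$ and for the Dirichlet form. The Neumann eigenfunctions of $R$ are
\begin{equation}\label{eq:neu}
\phi_{mn}=\cos\frac{m\pi x}{a}\,\cos\frac{n\pi y}{h},\qquad
\E(\phi_{mn})=2\pi^2\Big(m^2t+\frac{n^2}{t}\Big),\qquad m,n\ge0,
\end{equation}
and $\phi_{mn}$ has the parity of $m+n$. Hence every even $v\in H^1(R)\setminus\{0\}$ with
zero mean satisfies
\begin{equation}\label{eq:even}
\E(v)\ge\mu_e(t):=2\pi^2\min\Big\{t+\frac1t,\ 4t,\ \frac4t\Big\}.
\end{equation}

\subsection{Rearrangements}
For $f\in L^2(\R/2a\Z)$, let $f^\#$ be the nonincreasing function on $(0,a)$ such that
$2|\{f^\#>c\}|=|\{f>c\}|$ for all $c\in\R$. We use three classical facts. The first two can
be found in \cite{Kawohl}.
\begin{enumerate}[(R1)]
\item The map $f\mapsto f^\#$ preserves order, and
$2\|f^\#-g^\#\|_{L^2}^2\le\|f-g\|_{L^2}^2$.
\item If $f\in H^1$, then $f^\#\in H^1(0,a)$, $f^\#(0)=\max f$, $f^\#(a)=\min f$, and
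$2\|(f^\#)'\|_{L^2}^2\le\|f'\|_{L^2}^2$.
\item If equality holds in (R2), and $f^\#$ is of class $C^1$ in $(0,a)$ with negative
derivative, then $f$ is a translate of the even extension of $f^\#$.
\end{enumerate}
Property (R3) is the theorem of Brothers and Ziemer \cite{BZ} in dimension one, applied to
$f-\min f$ after cutting the circle at a minimum point.

For $w\in H^1(C)$ we define $w^\#$ on $R$ by rearranging $w(\cdot,y)$ for each $y$.

\begin{Lemma}\label{l:rearr}
Let $w\in H^1(C)\setminus\{0\}$ and $W=w^\#$. Then $W\in H^1(R)$, $2\int_RW=\int_Cw$ and
$\E(W)\le\E(w)$. If $\E(W)=\E(w)$, and $W$ is smooth in $R$ with $\partial_xW<0$, then there
is $\xi\in\R$ such that $w(x,y)=\widetilde W(x-\xi,y)$.
\end{Lemma}

\begin{proof}
The functions $w$ and $\widetilde W$ are equimeasurable. Property (R2) gives
$\|\partial_x\widetilde W\|_{L^2}\le\|\partial_xw\|_{L^2}$. Property (R1), applied to
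difference quotients in $y$, gives $\|\partial_y\widetilde W\|_{L^2}\le\|\partial_yw\|_{L^2}$.
This proves the first statement.

If $\E(W)=\E(w)$, both inequalities are equalities. By (R3), for almost every $y$ we have
$w(x,y)=\widetilde W(x-\xi(y),y)$ for some $\xi(y)$. Let $\hat w_n,\hat W_n\in H^1(0,h)$ be
the Fourier coefficients in $x$ of $w$ and $\widetilde W$. Then $\hat W_n$ is real and
$\hat w_n=\hat W_n\zeta^n$, where $\zeta=e^{-i\pi\xi/a}$. Since $\partial_xW<0$, the
coefficient $\hat W_1$ is positive in $(0,h)$. Hence $\zeta=\hat w_1/\hat W_1$ belongs to
$H^1_{\rm loc}(0,h)$. Since $|\zeta|=1$,
\[
|\hat w_n'|^2=|\hat W_n'|^2+n^2\hat W_n^2\,|\zeta'|^2 .
\]
By Parseval's identity, the equality
$\|\partial_y\widetilde W\|_{L^2}=\|\partial_yw\|_{L^2}$ forces $\zeta'=0$.
\end{proof}

\subsection{A one-sided eigenvalue problem}
Consider the closed convex cones
\[
K=\{w\in H^1(R):\ w(0,\cdot)\ge0,\ w(a,\cdot)\le0\},\qquad
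K_o=\{w\in K:\ w\text{ is odd}\},
\]
and define
\begin{equation}\label{eq:mu}
\mu(t)=\min_{w\in K_o\setminus\{0\}}\E(w).
\end{equation}
The minimum is attained, by Rellich's theorem. After rescaling $R$ to the unit square, $\E$
becomes $2\int(t\,w_x^2+t^{-1}w_y^2)/\int w^2$. Hence $\mu$ depends only on $t$, and it is
continuous, because $\mu(t')\le\max\{t'/t,\,t/t'\}\,\mu(t)$.

\begin{Lemma}\label{l:minimizers}
Let $W$ be a minimizer in \eqref{eq:mu}.
\begin{enumerate}[\rm(i)]
\item $W$ is smooth in $(0,a)\times[0,h]$, where it solves $-\Delta W=\frac{\mu(t)}{2ah}W$.
\item If $W$ is nonincreasing in $x$, then $\partial_xW<0$ in $(0,a)\times[0,h]$.
\item There is a minimizer which is nonincreasing both in $x$ and in $y$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Let $\phi\in C^\infty(\overline R)$ vanish near the vertical sides. Its odd part is an
admissible variation with either sign, and its even part is orthogonal to $W$. So $W$ solves
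the equation weakly, with Neumann conditions on the horizontal sides. By even reflections it
extends to a smooth solution in $(0,a)\times\R$.

(ii) In that strip $-\partial_xW$ is a nonnegative solution of the same equation, hence it is
superharmonic. So it is either positive or identically zero. In the second case $W$ depends
only on $y$, and the sign conditions give $W=0$.

(iii) Replace $W$ by $(\widetilde W)^\#$, which is its nonincreasing rearrangement in $x$.
This operation commutes with $w\mapsto-w\circ\sigma$, preserves $K$ by (R2), and does not
increase $\E$. Then perform the same operation in the variable $y$. Again oddness is preserved
and $\E$ does not increase. Monotonicity in $x$ is preserved by (R1). Finally,
$x\mapsto W(x,\cdot)$ is continuous from $[0,a]$ to $L^2(0,h)$. So by (R1) the traces on the
vertical sides are replaced by their rearrangements, and they keep their signs.
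\end{proof}

\section{Poincar\'e type inequalities}\label{sec:poinc}

We first bound the energy in the class $\cZ$ in terms of $\mu$.

\begin{Lemma}\label{l:slab}
Every $w\in\cZ\setminus\{0\}$ satisfies
\[
\E(w)\ge\frac{\pi^2t}{2}\qquad\text{and}\qquad\E(w)\ge\min\{\mu(t),\mu_e(t)\}.
\]
If $\E(w)\le\mu(t)<\mu_e(t)$, then $W=w^\#$ is a minimizer in \eqref{eq:mu}, and
$w(x,y)=\widetilde W(x-\xi,y)$ for some $\xi\in\R$.
\end{Lemma}

\begin{proof}
If $f\in H^1(\R/2a\Z)$ has a zero, then $\int|f'|^2\ge\frac{\pi^2}{4a^2}\int f^2$. This gives
the first inequality.

Let $W=w^\#$. Since $w(\cdot,y)$ has a zero, (R2) shows that $W\in K$. Write $W=W_o+W_e$, with
\[
W_o=\tfrac12(W-W\circ\sigma),\qquad W_e=\tfrac12(W+W\circ\sigma).
\]
The cone $K$ is convex and invariant under $w\mapsto-w\circ\sigma$, so $W_o\in K_o$. The
function $W_e$ is even and has zero mean. By orthogonality, \eqref{eq:even} and \eqref{eq:mu},
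\[
2ah\int_R|\nabla W|^2\ge\mu(t)\int_RW_o^2+\mu_e(t)\int_RW_e^2 .
\]
Together with Lemma \ref{l:rearr}, this gives the second inequality.

If $\E(w)\le\mu(t)<\mu_e(t)$, we get $W_e=0$ and $\E(W)=\E(w)=\mu(t)$. We conclude by Lemma
\ref{l:minimizers} and the equality case of Lemma \ref{l:rearr}.
\end{proof}

Next we pass from periodic partitions to $\cZ$. Fix $k\ge1$ and $b\in\R$, and set
\[
e=(2a,0),\qquad f=(b,kh),\qquad\Gamma=\Z e+\Z f,\qquad F=(0,2a)\times(0,kh).
\]
Up to a rotation, every lattice has this form, and $e$ can be any prescribed primitive vector.
We then have
\begin{equation}\label{eq:param}
2ah=\frac{|\Gamma|}{k},\qquad t=\frac{2|\Gamma|}{k|e|^2}.
\end{equation}

\begin{Definition}\label{d:system}
A \emph{system of level $\lambda$} is a family of nonzero functions
$U_1,\dots,U_k\in H^1_{\rm loc}(\R^2)$ such that
\begin{enumerate}[\rm(i)]
\item $U_i(\cdot+e)=U_i$ and $U_i(\cdot+f)=(-1)^kU_i$;
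\item $U_iU_j=0$ almost everywhere for $i\ne j$;
\item each $U_i$ has a zero on almost every horizontal line;
\item $\int_F|\nabla U_i|^2\le\lambda\int_FU_i^2$ for all $i$.
\end{enumerate}
\end{Definition}

The sign in (i) corresponds to a circulation $k/2$ along $f$.

\begin{Lemma}\label{l:periodize}
Let $u_1,\dots,u_k\in H^1(\R^2)\setminus\{0\}$ satisfy $\int|\nabla u_i|^2\le\lambda\int u_i^2$.
Assume that the product of any two of the functions $u_i(\cdot-\gamma)$, with different indices
$(i,\gamma)\in\{1,\dots,k\}\times\Gamma$, vanishes almost everywhere. Then the functions
\[
U_i=\sum_{m,n\in\Z}(-1)^{kn}u_i(\cdot-me-nf)
\]
form a system of level $\lambda$.
\end{Lemma}

\begin{proof}
The gradient of a Sobolev function vanishes almost everywhere on its zero set. So the terms of
the series are orthogonal in $H^1$ of any open set, the series converges in $H^1_{\rm loc}$, and
\[
\int_FU_i^2=\int_{\R^2}u_i^2,\qquad\int_F|\nabla U_i|^2=\int_{\R^2}|\nabla u_i|^2 .
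\]
Properties (i), (ii) and (iv) follow.

On almost every horizontal line all the terms are continuous, their pairwise products vanish
identically, and the series converges locally in $H^1$, hence pointwise. Suppose that $U_i$ has
no zero on such a line. Then the line is the disjoint union of the open sets where the single
terms are nonzero. By connectedness, one term has no zero on the line. Its translate by $e$ is
another term with no zero on the line, a contradiction.
\end{proof}

\begin{Lemma}\label{l:cut}
Let $U_1,\dots,U_k$ be a system of level $\lambda$. There are $y_0\in\R$ and a nonzero
combination $w=\sum_ic_iU_i$ such that the functions
\[
w_j(x,y)=w(x,y_0+jh+y),\qquad(x,y)\in C,\quad j\in\Z,
\]
belong to $\cZ$ and satisfy
\begin{equation}\label{eq:sum}
\sum_{j=0}^{k-1}\int_C\big(|\nabla w_j|^2-\lambda w_j^2\big)\le0 .
\end{equation}
In particular, $\E(w_j)\le2ah\lambda$ for some $j$ with $w_j\ne0$.
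\end{Lemma}

\begin{proof}
Let $g_i(y)$ be the integral of $U_i$ over $(0,2a)\times(y,y+h)$. The function $g_i$ is
continuous and $g_i(y+kh)=(-1)^kg_i(y)$. Set
\[
d(y)=\det\big(g_i(y+jh)\big)_{0\le j\le k-1,\ 1\le i\le k}.
\]
Replacing $y$ by $y+h$ permutes the rows cyclically and multiplies one of them by $(-1)^k$.
Hence $d(y+h)=(-1)^{k-1}(-1)^kd(y)=-d(y)$, and $d$ vanishes at some $y_0$. Choose
$(c_1,\dots,c_k)\ne0$ in the kernel of the corresponding matrix. Then every $w_j$ has zero mean.

If $w$ had no zero on a typical horizontal line, then by connectedness and (ii) one of the $U_i$
would have no zero there. This contradicts (iii), so $w_j\in\cZ$. Finally, by (i), (ii) and (iv),
the left-hand side of \eqref{eq:sum} equals
$\sum_ic_i^2\int_F(|\nabla U_i|^2-\lambda U_i^2)\le0$.
\end{proof}

\section{The hexagonal profile}\label{sec:profile}

In this section $h=\sqrt3\,a$ and $2ah=1$. Let $s=2h/3$, and place $\Hex$ so that its vertices
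are $(0,\pm s)$ and $(\pm a,\pm s/2)$. Its translates by $\Gamma_{a,h}$ tile the plane. Let
$\varphi$ be a positive first eigenfunction of $\Hex$, extended by zero. It has all the symmetries
of $\Hex$, and $\varphi\in H^2(\Hex)$ because $\Hex$ is convex \cite{Grisvard}. Define
\begin{equation}\label{eq:Phi}
\Phi=\sum_{m,n\in\Z}(-1)^n\varphi\big(\cdot-m(2a,0)-n(a,h)\big),\qquad W_0=\Phi|_R .
\end{equation}
The function $\Phi$ is even in $x$ and in $y$, and $\Phi(x+a,y+h)=-\Phi(x,y)$. Thus $W_0$ is odd
and $\widetilde W_0=\Phi|_C$.

The segment joining $(0,s)$ to $(a,s/2)$ divides $R$ into a quarter of $\Hex$, where $W_0>0$, and
a quarter of $\Hex+(a,h)$, where $W_0<0$ (Figure \ref{fig:1}). The function $W_0$ vanishes on the
two cracks $\{0\}\times(s,h)$ and $\{a\}\times(0,s/2)$. It follows that $W_0\in K_o$ and
$\E(W_0)=\Lambda$.

\begin{figure}[ht]\centering
\begin{tikzpicture}[scale=0.85]
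\draw (1.386,0.8)--(0,1.6)--(-1.386,0.8)--(-1.386,-0.8)--(0,-1.6)--(1.386,-0.8)--cycle;
\draw (2.772,3.2)--(1.386,4)--(0,3.2)--(0,1.6)--(1.386,0.8)--(2.772,1.6)--cycle;
\draw[dashed] (0,0) rectangle (1.386,2.4);
\draw[line width=2.2pt] (0,1.6)--(0,2.4);
\draw[line width=2.2pt] (1.386,0)--(1.386,0.8);
\fill (0,1.6) circle (3pt);
\fill (1.386,0.8) circle (3pt);
\node at (0.6,0.55) {$+$};
\node at (0.8,1.85) {$-$};
\node[below left] at (0,0) {$0$};
\node[above] at (1.386,2.4) {$(a,h)$};
\end{tikzpicture}
\caption{The rectangle $R$ (dashed), the two cracks and their tips.}
\label{fig:1}
\end{figure}

Let $Q(v,w)=\int_R(\nabla v\cdot\nabla w-\Lambda vw)$ and $Q(v)=Q(v,v)$.

\begin{Lemma}\label{l:signorini}
We have $Q(W_0,v)\ge0$ for every $v\in K$.
\end{Lemma}

\begin{proof}
Apply Green's formula in each of the two parts of $R$. The reflection in their common side maps
$\varphi$ to $\varphi(\cdot-(a,h))$, so the contributions of this side cancel. Outside the cracks,
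$\partial R$ lies on symmetry axes of the two hexagons, and the normal derivative of $W_0$
vanishes. Therefore
\[
Q(W_0,v)=-\int_s^h\partial_xW_0(0,y)\,v(0,y)\,dy+\int_0^{s/2}\partial_xW_0(a,y)\,v(a,y)\,dy .
\]
Now $W_0$ is negative to the right of the first crack and positive to the left of the second one.
Hence $\partial_xW_0\le0$ on both cracks, and both terms are nonnegative for $v\in K$.
\end{proof}

\begin{remark}\label{rem:tip}
The function $\Phi$ is an Aharonov--Bohm eigenfunction with poles at the vertices of the
honeycomb, written in the real gauge whose cuts are the vertical edges. Use polar coordinates at
the tip $(0,s)$, with $\theta\in(0,\pi)$ measured from the crack. A solution of the mixed
Dirichlet--Neumann problem behaves there like
\[
c_1r^{1/2}\sin\tfrac\theta2+c_3r^{3/2}\sin\tfrac{3\theta}2+\dots
\]
Its trace on the Neumann side is $c_1r^{1/2}+\dots$, and its outer normal derivative on the crack
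is $-\frac12c_1r^{-1/2}+\dots$. These can both be nonnegative only if $c_1=0$. So the fact that
$W_0$ lies in $K$ and satisfies Lemma \ref{l:signorini} depends on its vanishing to order
$\frac32$, which is the stationarity condition of \cite{AF}. A function in $K$, on the other hand,
may have its cracks anywhere on the vertical sides.
\end{remark}

\begin{Proposition}\label{p:hexagon}
We have $\mu(\sqrt3)=\Lambda>2\pi^2/\sqrt3$. The minimizers are the positive multiples of
$W_0(x,y)$ and of $W_0(x,h-y)$.
\end{Proposition}

\begin{proof}
By \eqref{eq:neu}, $\E(\phi_{01})=2\pi^2/\sqrt3$, while all the other odd eigenfunctions
$\phi_{mn}$ have $\E(\phi_{mn})\ge2\sqrt3\,\pi^2=\pi^2/a^2$. Since $W_0$ is odd and is not a
multiple of $\phi_{01}$, we have $\Lambda>2\pi^2/\sqrt3$. Since $\Hex$ contains a disk of radius
$a$, we have $\Lambda\le j_0^2/a^2<\pi^2/a^2$.

Hence, on odd functions, $Q$ has exactly one negative direction and no kernel. More precisely,
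\[
Q(v,w)=\langle v',w'\rangle_*-\alpha(v)\alpha(w),
\]
where $v'$ is the component of $v$ orthogonal to $\phi_{01}$, $\langle\cdot,\cdot\rangle_*$ is a
scalar product, and $\alpha(v)$ is a fixed positive multiple of $\int_Rv\,\phi_{01}$. From
$Q(W_0)=0$ we get $\|W_0'\|_*=|\alpha(W_0)|>0$.

Let $v\in K_o\setminus\{0\}$ satisfy $Q(v)\le0$. Then $\|v'\|_*\le|\alpha(v)|$ and
$\alpha(v)\ne0$. The reflection $y\mapsto h-y$ preserves $K_o$ and $Q$, and changes the sign of
$\alpha$. So, after reflecting $v$ if necessary, $\alpha(v)\alpha(W_0)>0$. By Lemma
\ref{l:signorini} and the Cauchy--Schwarz inequality,
\[
0\le Q(W_0,v)\le\|W_0'\|_*\|v'\|_*-|\alpha(W_0)|\,|\alpha(v)|\le0 .
\]
Thus $\|v'\|_*=|\alpha(v)|$, and $v'$ is a positive multiple of $W_0'$. Since $\alpha(v)$ and
$\alpha(W_0)$ have the same sign, $v$ is a positive multiple of $W_0$. This proves that $Q\ge0$
on $K_o$ and identifies the cases of equality.
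\end{proof}

\section{Monotonicity with respect to the lattice}\label{sec:mono}

We return to arbitrary $a,h>0$. If $\mu(t)$ is small enough, a minimizer produces a lattice tile.

\begin{Lemma}\label{l:tile}
Assume that $\mu(t)<2\pi^2t$. Then there is $u\in H^1(\R^2)\setminus\{0\}$ such that
$\E(u)=\mu(t)$ and $u\,u(\cdot-\gamma)=0$ almost everywhere for all
$\gamma\in\Gamma_{a,h}\setminus\{0\}$. Moreover,
\begin{equation}\label{eq:box}
\mu(t)\ge\frac{\pi^2}{2}\Big(t+\frac1t\Big).
\end{equation}
\end{Lemma}

\begin{proof}
Let $W$ be a minimizer which is nonincreasing in both variables. Its trace $W(0,\cdot)$ is
nonnegative and nonincreasing. We claim that it tends to $0$ as $y\to h$.

Otherwise $W(0,\cdot)\ge c>0$ and, by oddness, $W(a,\cdot)\le-c$. Then every odd
$\phi\in C^\infty(\overline R)$ is an admissible variation with either sign, so $W$ is a Neumann
eigenfunction of $R$. Since $\E(W)<2\pi^2t$, \eqref{eq:neu} shows that $W$ depends only on $y$.
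This contradicts the sign conditions, and the claim is proved.

As $W(x,y)\le W(0,y)$, the function $W^+$ has zero trace on $\{y=h\}$. It also has zero trace on
$\{x=a\}$, because $W\in K$. Hence
\[
u(x,y)=W^+(|x|,|y|)
\]
belongs to $H^1_0((-a,a)\times(-h,h))$, and we extend it by zero. Since $W$ is odd,
$\E(u)=\E(W^+)=\E(W)=\mu(t)$. Comparison with the first Dirichlet eigenvalue of this rectangle
gives \eqref{eq:box}.

The only translates of the rectangle by $\Gamma_{a,h}\setminus\{0\}$ which meet it are those by
$(\pm a,\pm h)$. By symmetry it is enough to consider $\gamma=(a,h)$. Then the overlap is $R$,
where $u=W^+$ and $u(\cdot-\gamma)=W^+\circ\sigma=W^-$. So the product vanishes.
\end{proof}

We now look at this tile from the direction of the primitive vector $(a,h)$. By \eqref{eq:param}
with $k=1$, the corresponding aspect ratio is
\[
\psi(t)=\frac{4ah}{a^2+h^2}=\frac{4t}{1+t^2}.
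\]

\begin{Lemma}\label{l:step}
If $\mu(t)<2\pi^2\min\{1,t\}$, then $\psi(t)\in(1,2]$ and $\mu(\psi(t))\le\mu(t)$.
\end{Lemma}

\begin{proof}
By \eqref{eq:box} we have $2\le t+1/t<4$, that is, $\psi(t)\in(1,2]$. Apply Lemmas
\ref{l:periodize} and \ref{l:cut}, with $k=1$, to the function $u$ of Lemma \ref{l:tile}, after a
rotation which makes $(a,h)$ horizontal. We obtain a nonzero function of class $\cZ$, on a cylinder
of aspect ratio $\psi(t)$, whose energy $\E$ is at most $\mu(t)$. By Lemma \ref{l:slab},
\[
\mu(t)\ge\min\{\mu(\psi(t)),\mu_e(\psi(t))\}.
\]
On $[1,2]$ we have $\mu_e\ge4\pi^2>\mu(t)$, and the conclusion follows.
\end{proof}

\begin{Proposition}\label{p:mu}
We have $\Lambda<2\pi^2$, and $\mu(t)\ge\min\{\Lambda,2\pi^2t\}$ for all $t>0$.
\end{Proposition}

\begin{proof}
Assume that $\mu(t)<2\pi^2\min\{1,t\}$. By Lemma \ref{l:step}, $\psi(t)$ satisfies the same
assumption, so the lemma can be iterated. The map $\psi$ sends $[1,2]$ into itself, and there
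\[
|\psi'(t)|=\frac{4(t^2-1)}{(1+t^2)^2}\le\frac12 .
\]
Hence the iterates of $t$ converge to the fixed point $\sqrt3$. By the continuity of $\mu$ and
Proposition \ref{p:hexagon}, we have shown that
\begin{equation}\label{eq:impl}
\mu(t)<2\pi^2\min\{1,t\}\quad\Longrightarrow\quad\mu(t)\ge\Lambda .
\end{equation}

Now take $a=\frac12$ and $h=1$. The function
\[
w(x,y)=\begin{cases}\cos\pi x\,\cos\pi y,&y\le\frac12,\\
\sin\pi x\,\cos\pi y,&y\ge\frac12,\end{cases}
\]
which corresponds to a brick wall of unit squares, belongs to $K_o$ and has $\E(w)=2\pi^2$. It is
not of class $C^1$ in $R$, so by Lemma \ref{l:minimizers} it is not a minimizer. Thus
$\mu(2)<2\pi^2$, and \eqref{eq:impl} gives $\Lambda\le\mu(2)<2\pi^2$. The second statement follows
from this and \eqref{eq:impl}.
\end{proof}

\section{The sharp inequality on the cylinder}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{t:poincare}]
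We must show that $\E(w)\ge\min\{\Lambda,2\pi^2t\}$ for $w\in\cZ\setminus\{0\}$. If $t\ge4$, the
first inequality in Lemma \ref{l:slab} gives $\E(w)\ge2\pi^2>\Lambda$. If $t<4$, then
\begin{equation}\label{eq:mue}
\mu_e(t)\ge2\pi^2\min\{1,4t\}>\min\{\Lambda,2\pi^2t\},
\end{equation}
and we conclude by the second inequality in Lemma \ref{l:slab} and Proposition \ref{p:mu}.
\end{proof}

We turn to the case of equality. The preceding proof and the last statement of Lemma \ref{l:slab}
give the following.

\begin{Lemma}\label{l:equality}
Let $2\pi^2t>\Lambda$, and let $w\in\cZ\setminus\{0\}$ satisfy $\E(w)\le\Lambda$. Then
$\mu(t)=\Lambda$, and $w(x,y)=\widetilde W(x-\xi,y)$ for some $\xi\in\R$ and some minimizer $W$ in
\eqref{eq:mu} which is nonincreasing in $x$.
\end{Lemma}

\begin{proof}
We must have $t<4$, so $\mu_e(t)>\Lambda$ by \eqref{eq:mue}. Lemma \ref{l:slab} then gives
$\mu(t)\le\E(w)\le\Lambda$, while $\mu(t)\ge\Lambda$ by Proposition \ref{p:mu}. Hence
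$\E(w)\le\mu(t)<\mu_e(t)$, and Lemma \ref{l:slab} applies again.
\end{proof}

\begin{Lemma}\label{l:strict}
If $\mu(t)=\Lambda<2\pi^2t$, then $t=\sqrt3$.
\end{Lemma}

\begin{proof}
Since $\Lambda<2\pi^2$, we can repeat the construction in the proof of Lemma \ref{l:step}. Let
$e'=(a,h)$ and $f'=\pm(2a,0)$. Choose the sign and the rotation so that, in the new coordinates,
$e'=(2a',0)$ and $f'=(b,h')$ with $a',h'>0$. Then
\begin{equation}\label{eq:shift}
\frac{h'}{a'}=\psi(t)>1,\qquad\frac{b}{2a'}=\frac{e'\cdot f'}{|e'|^2}=\pm\frac{2}{1+t^2}.
\end{equation}
Lemmas \ref{l:periodize} and \ref{l:cut} give a function $w$ with $w(\cdot+f')=-w$, such that
$w_0\in\cZ\setminus\{0\}$ and $\E(w_0)\le\Lambda$. By Lemma \ref{l:equality},
$w_0(x,y)=\widetilde W(x-\xi,y)$, where $W$ is a minimizer on $(0,a')\times(0,h')$ which is
nonincreasing in $x$.

Let $g=\widetilde W(\cdot,h')$. The relation $w(\cdot+f')=-w$ and the oddness of $W$ give,
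respectively,
\[
g(x+b)=-\widetilde W(x,0)\qquad\text{and}\qquad g(x+a')=-\widetilde W(x,0).
\]
So $g$ is invariant under the translation by $b-a'$. On the other hand, $g$ is even,
$2a'$-periodic and, by Lemma \ref{l:minimizers}, strictly decreasing in $(0,a')$. Hence its first
Fourier coefficient is nonzero, and $b-a'\in2a'\Z$.

By \eqref{eq:shift}, $2/(1+t^2)$ is equal to $\frac12$ or $\frac32$, that is, $t=\sqrt3$ or
$t=1/\sqrt3$. The second value is excluded, because $2\pi^2t>\Lambda>2\pi^2/\sqrt3$.
\end{proof}

\begin{Proposition}\label{p:rigid}
Let $2ah=1$ and $2\pi^2t>\Lambda$. If $w\in\cZ\setminus\{0\}$ satisfies $\E(w)\le\Lambda$, then
$t=\sqrt3$ and $w(x,y)=c\,\Phi(x-\xi,y)$ in $C$ for some $c\ne0$ and $\xi\in\R$, where $\Phi$ is
defined in \eqref{eq:Phi}.
\end{Proposition}

\begin{proof}
Combine Lemmas \ref{l:equality} and \ref{l:strict} with Proposition \ref{p:hexagon}, and note that
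$\Phi(x,h-y)=-\Phi(x+a,y)$.
\end{proof}

\section{Sharp bounds for periodic partitions}\label{sec:final}

We first prove the result for systems in the sense of Definition \ref{d:system}. By scaling, we may
assume that $2ah=1$.

\begin{Proposition}\label{p:system}
Let $2ah=1$ and let $U_1,\dots,U_k$ be a system of level $\lambda$. Then
$\lambda\ge\min\{\Lambda,\pi^2/a^2\}$. If $\lambda=\Lambda<\pi^2/a^2$, then $h=\sqrt3\,a$ and some
linear combination of the $U_i$ is a translate of $\Phi$.
\end{Proposition}

\begin{proof}
The inequality follows from Lemma \ref{l:cut} and Theorem \ref{t:poincare}.

Let $\lambda=\Lambda<\pi^2/a^2=2\pi^2t$, and let $w$ and $y_0$ be as in Lemma \ref{l:cut}. By Theorem
\ref{t:poincare} every term in \eqref{eq:sum} is nonnegative, so every term vanishes. Up to a sign,
$w_{j+k}$ is a horizontal translate of $w_j$. Hence, for every $j\in\Z$, either $w_j=0$ or
$\E(w_j)=\Lambda$. Since $w\ne0$, Proposition \ref{p:rigid} gives $t=\sqrt3$. Using also
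$\Phi(x+a,y+h)=-\Phi(x,y)$, we find numbers $\beta_j$, not all zero, and $\xi_j$ such that
\[
w(x,y_0+y)=\beta_j\,\Phi(x-\xi_j,y)\qquad\text{for }jh<y<(j+1)h .
\]
The zero set of the continuous function $\Phi(\cdot,jh)$ is a single coset of $2a\Z$. Comparing the
traces of $w$ from the two sides of each line $y=y_0+jh$, we see that all the $\beta_j$ are nonzero,
that the $\xi_j$ agree modulo $2a$, and then that the $\beta_j$ are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We scale so that $|\Gamma|=k$, and we take for $e$ a shortest vector of $\Gamma$. By \eqref{eq:param},
$2ah=1$ and $\pi^2/a^2=4\pi^2/\ell(\Gamma)^2$. Each $D_i$ has measure at most $|\Gamma|$, so it has a
first eigenfunction $u_i\in H^1_0(D_i)$, which we extend by zero. By Lemma \ref{l:periodize}, these
functions give a system of level $\lambda=\max_i\lambda_1(D_i)$. Proposition \ref{p:system} yields
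\eqref{eq:main}. Since $\Lambda<2\pi^2$, the condition $k\,\ell(\Gamma)^2\le2|\Gamma|$ implies
$k\Lambda\,\ell(\Gamma)^2<4\pi^2|\Gamma|$.

Assume now that $\lambda=\Lambda<4\pi^2/\ell(\Gamma)^2$. By Proposition \ref{p:system}, a translate $w$
of $\Phi$ is a sum of multiples of the functions $u_i(\cdot-\gamma)$. The components of $\{w\ne0\}$ are
the hexagons of a regular honeycomb. This honeycomb is $\Gamma$-invariant, because $|w|$ is
$\Gamma$-periodic.

Let $P$ be one of the hexagons and let $v$ be a term of the sum. At almost every point of $P$ we have
$v=0$ or $v=w$. So $v/w\in H^1_{\rm loc}(P)$ takes only the values $0$ and $1$, and it is constant.
Therefore $P$ is contained, up to a null set, in exactly one cell $D_i+\gamma$.

This defines a $\Gamma$-equivariant map from hexagons to cells. It is onto, because the cells are open,
nonempty and disjoint, and the hexagons cover the plane up to a null set. The group $\Gamma$ acts freely
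on the cells and on the hexagons, with $k$ orbits in both cases. So the map is a bijection, and each cell
differs from its hexagon by a null set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:two}]
Every planar lattice satisfies $\ell(\Gamma)^2\le\frac2{\sqrt3}|\Gamma|$. Hence Theorem \ref{t:main}
applies if $k=1$. It also applies if $k=2$ and $\ell(\Gamma)^2\le|\Gamma|$.

Let $k=2$ and $\ell(\Gamma)^2>|\Gamma|$. The first eigenfunctions of $D_1$ and $D_2$ project to functions
on the torus $\R^2/\Gamma$ whose product vanishes. A nonzero combination of them has zero mean, so
$\max_i\lambda_1(D_i)$ is at least the first positive eigenvalue of the torus. The dual lattice is
obtained from $\Gamma$ by a rotation and a dilation by $1/|\Gamma|$. Therefore
\[
\max_i\lambda_1(D_i)\ge\frac{4\pi^2\ell(\Gamma)^2}{|\Gamma|^2}>\frac{4\pi^2}{|\Gamma|}
>\frac{2\Lambda}{|\Gamma|}.
\]
The statement on tiles is the case $k=1$, with $|D|=|\Gamma|$.
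\end{proof}

\begin{proof}[Proof of Corollary \ref{c:one}]
The sets $D_i$ form a $\Gamma$-periodic $k$-partition for $\Gamma=\Z(\ell,0)+\Z(0,T)$, and
$\ell(\Gamma)\le\ell$. Since $\lambda<4\pi^2/\ell(\Gamma)^2$, inequality \eqref{eq:main} gives
$\lambda\ge k\Lambda/(\ell T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:AB}]
Multiplication by $e^{-i\pi x/2a}$ transforms $(i\nabla+A)^2$ into the Laplacian acting on functions such
that
\[
\phi(x+2a,y)=-\phi(x,y),\qquad\phi(x,y+kh)=\phi(x,y).
\]
This operator is real. So, for each $i$, there is a real first eigenfunction $\phi_i$ with these
properties, vanishing outside the preimage of $D_i$. As in \cite{HHOO}, antiperiodicity forces $\phi_i$
to have a zero on almost every horizontal line. Since $k$ is even, the functions $U_i=|\phi_i|$ form a
system of level $\max_i\lambda_1^A(D_i)$, with $b=0$. Here $\pi^2/a^2=2\sqrt3\,\pi^2>\Lambda$, so
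Proposition \ref{p:system} gives the inequality.

An open hexagon is simply connected, so $A$ can be removed there by a change of gauge. Hence the honeycomb
gives equality. Conversely, if equality holds, a combination of the $U_i$ is a translate of $\Phi$. As in
the proof of Theorem \ref{t:main}, each of the $k$ hexagons of the corresponding tiling of $\T_k$ is
contained in one of the $D_i$ up to a null set, and every $D_i$ occurs. So the $D_i$ coincide with these
hexagons up to null sets.
\end{proof}

\end{document}
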